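\documentclass[a4paper,12pt]{article}

\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2cm]{geometry}
\usepackage{enumitem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\emb}{\rightsquigarrow}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\rmax}{rmax}
\DeclareMathOperator{\ini}{in}

\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{remark}
\newtheorem{rmk}[thm]{Remark}

\title{On the flexibility of lagrangian products\\ and a symplectic second theorem of Minkowski}
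\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We construct optimal symplectic embeddings between lagrangian products with a cube, or equivalently between toric domains, in every dimension. Up to an arbitrarily small dilation, every convex toric domain in $\R^{2n}$ contains a symplectic copy of the ellipsoid whose axes are its first $n$ Gutt--Hutchings capacities. Hence $c_1c_2\cdots c_n\le n!\vol$, a sharp inequality which strengthens Viterbo's inequality for these domains as Minkowski's second theorem strengthens his first. Moreover, every symmetric convex toric domain is filled by an explicit toric domain of the same volume, and every symmetric concave one fills such a domain. The proofs degenerate K\"ahler potentials along a flag that is in general position with respect to the torus action.
\end{abstract}

\section{Introduction}

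Gromov's non-squeezing theorem \cite{gromov} raised the problem of deciding when one domain of $\R^{2n}$ embeds symplectically in another. In dimension four there are sharp answers for large classes of toric domains (cf.\ \cite{ms,fm,cg}). Far fewer are known in higher dimensions. Among them are volume filling embeddings of ellipsoids \cite{bh}, the agreement of the normalized capacities on monotone toric domains \cite{ghr,cgh} and, recently, the solution of the ball packing problem for a ball \cite{oai_pack} and the Gromov width of symmetric polar products \cite{oai_polar}.

Ramos and Sepe \cite{rs} identified the lagrangian product of a cube and a balanced region with a toric domain. They deduced that inclusion is optimal for many pairs of these products, for instance when a symmetric convex region is mapped into a symmetric concave one. Their method does not produce embeddings that are better than inclusion.

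This paper provides such embeddings for all convex and all concave regions (see Theorem \ref{thm:main}). For symmetric regions they fill the volume, so they cannot be improved. One consequence is an analog of Minkowski's second theorem (see Theorem \ref{thm:mink}). Others are exact solutions of several families of embedding problems in all dimensions, in which the gain over inclusion is unbounded as the dimension grows (see Section \ref{sec:emb}).

\subsection{Lagrangian products}

For $A,B\subset\R^n$, the \emph{lagrangian product} $A\times_LB$ is the set $\{(x,y)\mid x\in A,\ y\in B\}$ with the form $\omega_0=\sum dx_i\wedge dy_i$. For $p\in\,]0,\infty[$ let $B^n_p=\{\sum|x_i|^p<1\}$, and let $B^n_\infty=\,]-1,1[^n$.

We use the terminology of \cite{rs}. A nonempty bounded open set $A\subset\R^n$ is a \emph{balanced region} if, together with $x$, it contains every $x'$ with $|x_i'|\le|x_i|$ for all $i$. It is \emph{symmetric} if permutations of the coordinates preserve it, \emph{convex} if it is a convex set, and \emph{concave} if $\R^n_{\ge0}\smallsetminus A$ is a convex set.

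We write $|x|=\sum|x_i|$ for $x\in\R^n$. For $S\subset\{1,\dots,n\}$, we denote by $\R^S$ and $\C^S$ the corresponding coordinate subspaces.

\begin{definition}\label{def:radii}
The \emph{successive outer and inner radii} of a balanced region $A$ are
\[
d_j(A)=\min_{\#S=j}\ \sup\{|x| \mid x\in\R^S\cap A\},\qquad
b_j(A)=\max_{\#S=j}\ \inf\{|x| \mid x\in\R^S\smallsetminus A\},
\]
where $j=1,\dots,n$. If $A$ is symmetric, its \emph{gap transform} is the balanced region
\[
A^\sharp=\{y\in\R^n\mid\rho(y)\in A\},\qquad\text{where}\quad\rho(y)_i=\sum_{j\ge i}\frac{|y_j|}{j}.
\]
\end{definition}

On $\R^n_{\ge0}$ the map $\rho$ is linear, has determinant $1/n!$, and has image the chamber $\{x_1\ge\dots\ge x_n\ge0\}$. Therefore
\begin{equation}\label{eq:vol}
\vol(A^\sharp)=\vol(A).
\end{equation}
The same change of variables appears in R\'enyi's representation of order statistics \cite{renyi}.

For open sets $X,Y\subset\R^{2n}$ we write $X\emb Y$ if every compact subset of $X$ has a neighborhood that embeds symplectically in $Y$. This relation is transitive. Set $D(a_1,\dots,a_n)=\{y\in\R^n\mid\sum|y_j|/a_j<1\}$. Our main result is the following.

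\begin{thm}\label{thm:main}
Let $A\subset\R^n$ be a balanced region.
\begin{enumerate}[label=(\roman*)]
\item If $A$ is convex, then $B^n_\infty\times_LD(d_1(A),\dots,d_n(A))\emb B^n_\infty\times_LA$.
\item If $A$ is concave, then $B^n_\infty\times_LA\emb B^n_\infty\times_LD(b_1(A),\dots,b_n(A))$.
\item If $A$ is convex and symmetric, then $B^n_\infty\times_LA^\sharp\emb B^n_\infty\times_LA$.
\item If $A$ is concave and symmetric, then $B^n_\infty\times_LA\emb B^n_\infty\times_LA^\sharp$.
\end{enumerate}
In (iii) and (iv) the source and the target have the same volume.
\end{thm}

\subsection{Toric domains}

Let $\mu(z)=(\pi|z_1|^2,\dots,\pi|z_n|^2)$ on $\C^n$. A \emph{moment region} is a set $\Omega=A\cap\R^n_{\ge0}$ with $A$ balanced, and its \emph{toric domain} is $X_\Omega=\mu^{-1}(\Omega)$. We apply the adjectives above and Definition \ref{def:radii} to $\Omega$ through $A$. The toric domain of $D(a_1,\dots,a_n)\cap\R^n_{\ge0}$ is the ellipsoid $E(a_1,\dots,a_n)$. By \cite[Theorem 7]{rs}, for every balanced region $A$ there is a symplectomorphism
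\begin{equation}\label{eq:rs}
B^n_\infty\times_LA\cong X_{4\Omega}.
\end{equation}

A moment region is closed under decreasing coordinates, so $a\overline\Omega\subset b\Omega$ whenever $0<a<b$. Thus $X_\Omega\emb X_{\Omega'}$ means exactly that $X_\Omega$ embeds symplectically in $X_{r\Omega'}$ for every $r>1$. By compactness we also get
\begin{equation}\label{eq:gap}
\operatorname{dist}\bigl(a\overline\Omega,\ \R^n_{\ge0}\smallsetminus b\Omega\bigr)>0\qquad(0<a<b).
\end{equation}

All four parts of Theorem \ref{thm:main} come from one statement. For each nonempty $S\subset\{1,\dots,n\}$ choose any $x_S\in\R^S\cap\R^n_{\ge0}$ with $|x_S|=1$. Define polytopes
\[
Q_j=\conv\{x_S\mid\#S=j\},\qquad Q(y)=y_1Q_1+\dots+y_nQ_n\quad(y\in\R^n_{\ge0}).
\]
For a moment region $\Omega$, put
\[
\Omega^-=\{y\in\R^n_{\ge0}\mid Q(y)\subset\Omega\},\qquad
\Omega^+=\{y\in\R^n_{\ge0}\mid Q(y)\cap\Omega\neq\emptyset\}.
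\]
These sets contain $0$, are relatively open and are closed under decreasing coordinates. They are bounded because $|x|=|y|$ for $x\in Q(y)$. So they are moment regions.

\begin{thm}\label{thm:tor}
For every choice of the vectors $x_S$ the following hold.
\begin{enumerate}[label=(\alph*)]
\item If $\Omega$ is convex, then $X_{\Omega^-}\emb X_\Omega$.
\item If $\Omega$ is concave, then $X_\Omega\emb X_{\Omega^+}$.
\end{enumerate}
\end{thm}

\begin{proof}[Proof of Theorem \ref{thm:main}, assuming Theorem \ref{thm:tor}]
By \eqref{eq:rs} and scaling, it suffices to prove the corresponding statements for $X_\Omega$, where $\Omega=A\cap\R^n_{\ge0}$. Let $\Gamma=\R^n_{\ge0}\smallsetminus\Omega$.

(i) By the definition of $d_j$, we can choose $x_S$ with $d_jx_S\in\overline\Omega$ whenever $\#S=j$. Then $d_jQ_j\subset\overline\Omega$. If $r=\sum y_j/d_j<1$, convexity gives $Q(y)\subset r\overline\Omega\subset\Omega$. Hence $E(d_1,\dots,d_n)\subset X_{\Omega^-}$.

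(ii) Choose $x_S$ with $b_jx_S\in\Gamma$ whenever $\#S=j$. If $r=\sum y_j/b_j\ge1$, convexity of $\Gamma$ gives $Q(y)\subset r\Gamma\subset\Gamma$. Hence $X_{\Omega^+}\subset E(b_1,\dots,b_n)$.

(iii), (iv) Let $x_S$ have all its coordinates in $S$ equal to $1/\#S$. Then $Q(y)$ is invariant under permutations. Its support function at a vector $v$ with $v_1\ge\dots\ge v_n$ is
\[
\sum_jy_j\,\frac{v_1+\dots+v_j}{j}=\ip{\rho(y)}{v}.
\]
So $Q(y)$ is the convex hull of the permutations of $\rho(y)$. A permutation invariant convex set therefore contains $Q(y)$ if and only if it contains $\rho(y)$. Applying this to $\Omega$ gives $\Omega^-=\Omega^\sharp$ in case (iii), and applying it to $\Gamma$ gives $\Omega^+=\Omega^\sharp$ in case (iv). The volumes agree by \eqref{eq:vol}.
\end{proof}

\begin{rmk}\label{rmk:context}
Obtaining symplectic embeddings from initial terms of holomorphic functions is an idea from the theory of Newton--Okounkov bodies, due to Kaveh \cite{kaveh} and Witt Nystr\"om \cite{wn}. The gluing in Section \ref{sec:convex} follows the latter. The closest earlier computation is that of Fulger and Lozovanu \cite{fl_curves} for products of curves. Together with \cite{wn}, it essentially contains the case of Theorem \ref{thm:main}(iii) in which $A$ is a cube. In dimension four that case is part of \cite{fm}. Algebro-geometric versions of Minkowski's second theorem were given in \cite{ai,fl_minima}, and part (i) is a symplectic relative of these.

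In the concave case the degeneration is used near a pole instead of near infinity, and the embedding goes the other way. We replace a logarithmic pole by a weaker one as is done for balls in \cite{oai_polar}. Part (ii) refines, for concave domains, the optimal embedding into a cylinder found in \cite{cgh}.
\end{rmk}

\subsection{Symplectic capacities}

Gutt and Hutchings \cite{gh} defined capacities $c_1\le c_2\le\cdots$ of star-shaped domains, which scale like area and are monotone under symplectic embeddings. They are therefore monotone under $\emb$ on the domains considered here. For an ellipsoid $E(a_1,\dots,a_n)$, the number $c_k$ is the $k$th term in the ordered list, with repetitions, of the positive integer multiples of the $a_j$. With $\N=\{0,1,2,\dots\}$, \cite[Theorem 1.6]{gh} states that for convex $\Omega$
\begin{equation}\label{eq:gh}
c_k(X_\Omega)=\min\Bigl\{\sup_{x\in\Omega}\ip{v}{x}\ \Big|\ v\in\N^n,\ |v|=k\Bigr\}.
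\end{equation}

Viterbo's inequality $c_1^n\le n!\vol$ \cite{viterbo} fails for general convex domains \cite{hko}. It holds for convex toric domains, since they contain a ball of capacity $c_1$ (cf.\ \cite{ghr}). For these domains, each factor $c_1$ can be replaced by the next capacity in the sequence.

\begin{thm}\label{thm:mink}
Every convex toric domain $X\subset\R^{2n}$ satisfies
\[
E\bigl(c_1(X),\dots,c_n(X)\bigr)\emb X.
\]
In particular, $c_1(X)\,c_2(X)\cdots c_n(X)\le n!\vol(X)$.
\end{thm}

\begin{proof}
Write $X=X_\Omega$. In \eqref{eq:gh} take $v$ to be the indicator vector of a set $S$ with $\#S=j$. The projection of $\Omega$ to $\R^S$ is $\Omega\cap\R^S$, so $c_j(X)\le d_j(\Omega)$. Now apply Theorem \ref{thm:main}(i) and the formula $\vol E(a_1,\dots,a_n)=a_1\cdots a_n/n!$.
\end{proof}

Equality holds on an $n$-parameter family that contains both the ball and the polydisk with equal factors (see Example \ref{ex:lorentz}).

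\begin{rmk}\label{rmk:scope}
Convexity of $\Omega$ in Theorem \ref{thm:mink} cannot be replaced by convexity of $X$. The lagrangian bidisk $B_2^2\times_LB_2^2$ is a concave toric domain \cite{ramos}. The formula of \cite{gh} for concave domains gives $c_1c_2=4\cdot3\sqrt3$, which exceeds twice its volume $\pi^2$.

Our results do not decide every embedding problem between convex or concave toric domains, and they do not treat general products without a cube factor. We also do not claim that $\emb$ can be replaced by an embedding of the whole open source.
\end{rmk}

\subsection{Outline of the paper}

Section \ref{sec:emb} derives sharp embedding results from Theorem \ref{thm:main}. Section \ref{sec:proof} proves Theorem \ref{thm:tor} and is independent of Section \ref{sec:emb}.

\section{Symplectic embeddings}\label{sec:emb}

\subsection{Concave domains into convex domains}

Embeddings of symmetric convex domains into symmetric concave ones are rigid \cite{rs}. In the opposite direction there is a wide range in which Gromov's theorem is the only obstruction.

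\begin{thm}\label{thm:cc}
Let $\Omega$ be a concave and $\Omega'$ a convex moment region. If $b_{n+1-j}(\Omega)\le d_j(\Omega')$ for all $j$, then $X_\Omega\emb X_{\Omega'}$. If instead
\begin{equation}\label{eq:ratio}
\frac{b_{n+1-j}(\Omega)}{b_n(\Omega)}\le\frac{d_j(\Omega')}{d_1(\Omega')}\qquad\text{for all }j,
\end{equation}
then $X_\Omega\emb X_{r\Omega'}$ if and only if $r\ge b_n(\Omega)/d_1(\Omega')$.
\end{thm}

\begin{proof}
Reversing the order of the complex coordinates is symplectic. So parts (ii) and (i) of Theorem \ref{thm:main} give
\[
X_\Omega\emb E\bigl(b_n(\Omega),\dots,b_1(\Omega)\bigr)\subset E\bigl(d_1(\Omega'),\dots,d_n(\Omega')\bigr)\emb X_{\Omega'}.
\]
This proves the first assertion. Applied to $r\Omega'$, it proves sufficiency in the second. For necessity, note that $X_\Omega$ contains the ball of capacity $b_n(\Omega)$, while $X_{r\Omega'}$ lies in a symplectic cylinder of capacity $rd_1(\Omega')$, and use \cite{gromov}.
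\end{proof}

For $p,q\ge1$, inclusion is the optimal way of embedding $B^n_\infty\times_LB^n_p$ in $B^n_\infty\times_LrB^n_q$ \cite{rs}. This changes as soon as $p<1$.

\begin{cor}\label{cor:pq}
Let $0<p\le1\le q\le\infty$ with $1/p+1/q\le2$. Then
\[
B^n_\infty\times_LB^n_p\emb B^n_\infty\times_LrB^n_q\iff r\ge n^{1-1/p}.
\]
\end{cor}

\begin{proof}
We have $b_j(B^n_p)=j^{1-1/p}$ and $d_j(B^n_q)=j^{1-1/q}$. Since $j(n+1-j)\ge n$,
\[
\Bigl(\frac{n}{n+1-j}\Bigr)^{1/p-1}\le j^{1/p-1}\le j^{1-1/q},
\]
which is \eqref{eq:ratio}.
\end{proof}

Inclusion requires $r\ge1$. For $p=1/2$ and $q=\infty$, the optimal value of $r$ is therefore smaller by the factor $n$.

\subsection{Ellipsoids}

\begin{thm}\label{thm:ell}
Let $0<a_1\le\dots\le a_n\le2a_1$ and let $\Omega$ be any convex moment region. The following are equivalent:
\begin{enumerate}[label=(\arabic*)]
\item $E(a_1,\dots,a_n)\emb X_\Omega$;
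\item $a_j\le c_j(X_\Omega)$ for $j=1,\dots,n$;
\item $a_j\le d_j(\Omega)$ for $j=1,\dots,n$.
\end{enumerate}
\end{thm}

\begin{proof}
As $a_n\le2a_1$, the first $n$ capacities of the ellipsoid are $a_1,\dots,a_n$. Hence (1) implies (2). We saw that $c_j(X_\Omega)\le d_j(\Omega)$, so (2) implies (3). Finally (3) implies (1) by Theorem \ref{thm:main}(i).
\end{proof}

\begin{example}\label{ex:lorentz}
Let $x_1^*\ge\dots\ge x_n^*$ be the coordinates of $x\in\R^n_{\ge0}$ in decreasing order. For $v_1\ge\dots\ge v_n\ge0$ with $v_1>0$, the region $\Omega=\{\sum v_ix_i^*<1\}$ is convex and symmetric. The toric domain of its gap transform is
\[
X_{\Omega^\sharp}=E\Bigl(\frac1{v_1},\frac2{v_1+v_2},\dots,\frac n{v_1+\dots+v_n}\Bigr),
\]
and by Theorem \ref{thm:main}(iii) this ellipsoid fills $X_\Omega$.

Its axes are $c_1(X_\Omega),\dots,c_n(X_\Omega)$. Indeed, a vector of $\N^n$ with sum $j\le n$ is supported in some $S$ with $\#S=j$, and averaging it over the permutations of $S$ gives the indicator vector of $S$. So \eqref{eq:gh} yields $c_j=d_j$ for every symmetric convex region, and here $d_j=j/(v_1+\dots+v_j)$. Thus equality holds in Theorem \ref{thm:mink}. For $v=(1,0,\dots,0)$ we obtain the filling of the polydisk $P(1,\dots,1)$ by $E(1,2,\dots,n)$.
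\end{example}

Every symmetric convex toric domain is an ellipsoid up to a logarithmic factor.

\begin{cor}
Let $\Omega$ be convex and symmetric, and put $c_j=c_j(X_\Omega)$ and $H=1+\frac12+\dots+\frac1n$. Then
\[
E(c_1,\dots,c_n)\emb X_\Omega\subset E(Hc_1,\dots,Hc_n).
\]
\end{cor}

\begin{proof}
The first relation is Theorem \ref{thm:mink}. For $x\in\Omega$ we have $jx_j^*\le x_1^*+\dots+x_j^*<d_j=c_j$. As the $c_j$ increase, $\sum x_j/c_j\le\sum x_j^*/c_j<H$.
\end{proof}

\section{From initial terms to symplectic embeddings}\label{sec:proof}

We prove Theorem \ref{thm:tor} by comparing two torus actions on $\C^n$. One is diagonal in the coordinates $z$, and the other in linear coordinates $\zeta$ in general position. The argument has three steps.
\begin{enumerate}[label=(\roman*)]
\item For each $\beta\in\N^n$ we construct a polynomial with initial term $\zeta^\beta$ whose exponents in $z$ lie close to $Q(\beta)$ (Section \ref{sec:poly}).
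\item We recall how invariant K\"ahler potentials describe toric domains and how potentials can be glued (Section \ref{sec:pot}).
\item We use the polynomials to build a potential that is invariant under one torus on an inner region and under the other outside a compact set (Sections \ref{sec:convex} and \ref{sec:concave}).
\end{enumerate}
Distances in $\R^n$ are measured with $|\cdot|$, and $\|z\|$ is the Hermitian norm on $\C^n$.

\subsection{A family of polynomials}\label{sec:poly}

Put $\zeta_i=\sum_{l=1}^nl^{\,i-1}z_l$ for $i=1,\dots,n$. These are linear coordinates, and we write $z=T\zeta$ for the inverse change of coordinates. Let
\[
L_j=\{\zeta_1=\dots=\zeta_{j-1}=0\},\qquad L_1=\C^n.
\]
Since Vandermonde determinants do not vanish,
\begin{equation}\label{eq:generic}
\text{every nonzero point of $L_j$ has at least $j$ nonzero $z$-coordinates.}
\end{equation}
For a nonzero polynomial $f$, let $\ini(f)$ be the term of its expansion in $\zeta$ whose exponent is lexicographically smallest, the exponent of $\zeta_1$ being compared first. Then $\ini(fg)=\ini(f)\ini(g)$. The \emph{$z$-exponents} of $f$ are the $\alpha\in\N^n$ such that $z^\alpha$ occurs in its expansion in $z$.

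\begin{prop}\label{prop:poly}
For every $\epsilon>0$ there is $C_\epsilon$ with the following property. For each $\beta\in\N^n$ there is a homogeneous polynomial $f_\beta$ of degree $|\beta|$ such that $\ini(f_\beta)=\zeta^\beta$ and every $z$-exponent of $f_\beta$ lies within distance $\epsilon|\beta|+C_\epsilon$ of $Q(\beta)$.
\end{prop}

\begin{proof}
We have $Q(\beta)=\sum\beta_jQ_j$. Initial terms are multiplicative, and every $z$-exponent of a product is a sum of $z$-exponents of the factors. So it suffices to treat $\beta=me_j$, with a constant independent of $m$.

Choose an integer $D\ge1$ and, for each $S$ with $\#S=j$, a vector $\alpha_S\in\N^n\cap\R^S$ such that
\[
|\alpha_S|=D,\qquad|\alpha_S-Dx_S|\le\epsilon D.
\]
By \eqref{eq:generic}, the origin is the only common zero of the monomials $z^{\alpha_S}$ on $L_j$. By the Nullstellensatz there is $m_0\ge D$ such that every form on $L_j$ of degree $m>m_0$ can be written as $\sum_Sz^{\alpha_S}g_S$, with forms $g_S$ of degree $m-D$.

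Apply this repeatedly, starting from $\zeta_j^m$. We find $m=ND+r$ with $0\le r\le m_0$ and an identity on $L_j$
\[
\zeta_j^m=\sum_{S_1,\dots,S_N}z^{\alpha_{S_1}+\dots+\alpha_{S_N}}\,g_{S_1,\dots,S_N},
\]
where the $g_{S_1,\dots,S_N}$ are forms of degree $r$. Extend them to forms on $\C^n$, and let $f$ be the resulting right hand side.

Since $f$ restricts to $\zeta_j^m$ on $L_j$, every other term of $f$ is divisible by one of $\zeta_1,\dots,\zeta_{j-1}$. Hence $\ini(f)=\zeta_j^m$. Each $z$-exponent of $f$ lies within $\epsilon ND+r$ of a point $D(x_{S_1}+\dots+x_{S_N})$ of $NDQ_j$. It therefore lies within $\epsilon m+2m_0$ of $mQ_j$.
\end{proof}

Finitely many of these polynomials can be degenerated to their initial terms at once. Let $\cB\subset\N^n$ be finite, let $m>\max_{\cB}|\beta|$ be an integer, and put $a_i=m^{n-i}$. For $s>0$ define
\[
T_s\zeta=T(s^{a_1}\zeta_1,\dots,s^{a_n}\zeta_n),\qquad
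f_{\beta,s}(\zeta)=s^{-\ip a\beta}f_\beta(T_s\zeta),
\]
where $f_\beta$ is regarded as a function of $z$. Each $T_s$ is a complex linear isomorphism. On exponents with entries less than $m$, the function $\ip a\cdot$ induces the lexicographic order. Therefore
\begin{equation}\label{eq:limit}
f_{\beta,s}\longrightarrow\zeta^\beta\quad\text{coefficientwise as }s\to0,\qquad\beta\in\cB.
\end{equation}

\subsection{K\"ahler potentials}\label{sec:pot}

Let $d^c=\frac{i}{4\pi}(\bar\partial-\partial)$, so that $dd^c(\pi\|z\|^2)=\omega_0$. By a \emph{potential} on an open set $U\subset\C^n$ we mean a smooth strictly plurisubharmonic function $\phi$. The form $dd^c\phi$ is then symplectic. The facts in this subsection are standard.

\begin{lemma}\label{lem:moser}
If two potentials $\phi_0,\phi_1$ on $U$ agree outside a compact subset of $U$, then $(U,dd^c\phi_0)$ and $(U,dd^c\phi_1)$ are symplectomorphic.
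\end{lemma}

\begin{proof}
The forms $dd^c((1-u)\phi_0+u\phi_1)$, $u\in[0,1]$, are symplectic. Their derivative in $u$ has the compactly supported primitive $d^c(\phi_1-\phi_0)$, so Moser's argument applies.
\end{proof}

Fix a smooth convex function $\kappa$ with $\kappa(u)=|u|$ for $|u|\ge1$, and put
\[
\rmax(u,u')=\tfrac12\bigl(u+u'+\kappa(u-u')\bigr).
\]
This function is convex, and its partial derivatives are nonnegative with sum $1$. So the $\rmax$ of two potentials is a potential. It equals their maximum wherever they differ by at least $1$.

For functions invariant under the standard torus action we use the variables $t_i=\log|z_i|^2$.

\begin{lemma}\label{lem:toric}
Let $U$ be $\C^n$ or an open polydisk centered at $0$, and let $\phi=F(|z_1|^2,\dots,|z_n|^2)$ be a potential on $U$, with $F$ smooth. There is a symplectic embedding $\Theta:(U,dd^c\phi)\to(\C^n,\omega_0)$ with the following properties.
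\begin{enumerate}[label=(\arabic*)]
\item $\mu\circ\Theta=\nabla_t\phi$ at points all of whose coordinates are nonzero.
\item Let $x\in\R^n_{\ge0}$ have support $S$. If $x=0$, or if the function $\phi|_{U\cap\C^S}-\sum_{i\in S}x_it_i$ of $(t_i)_{i\in S}$ has a critical point, then $\mu^{-1}(x)\subset\Theta(U)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $r_i=|z_i|^2$. Strict subharmonicity in $z_i$ says that $\partial_i(r_i\partial_iF)>0$. Integrating from $r_i=0$ shows that $\partial_iF>0$ everywhere. Hence
\[
\Theta(z)_i=z_i\sqrt{\partial_iF/\pi}
\]
defines a smooth equivariant map, and $\pi|\Theta_i|^2=r_i\partial_iF$. This gives (1) and (2).

Off the coordinate hyperplanes, $\Theta$ pulls back $\frac12\sum|z_i|^2d\arg z_i$ to $\frac1{2\pi}\sum r_i\partial_iF\,d\arg z_i=d^c\phi$. So $\Theta^*\omega_0=dd^c\phi$ everywhere, and $\Theta$ is a local diffeomorphism. It preserves the support of a point and the arguments of its nonzero coordinates. On the points with support $S$, the function $\phi$ is strictly convex in $(t_i)_{i\in S}$, so its gradient is injective. Thus $\Theta$ is injective.
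\end{proof}

\subsection{The convex case}\label{sec:convex}

\begin{proof}[Proof of Theorem \ref{thm:tor}(a)]
Fix $\lambda\in\,]0,1[$. It is enough to embed $X_{\lambda^4\Omega^-}$ in $X_\Omega$. For a positive integer $k$ let
\[
\cB=\N^n\cap k\lambda^3\overline{\Omega^-},\qquad
\cA_0=\N^n\cap k\lambda^2\overline\Omega,\qquad
\cA=\N^n\cap k\lambda\overline\Omega.
\]
For $\beta\in\cB$ we have $Q(\beta)\subset k\lambda^3\overline\Omega$, and $|\beta|/k$ is bounded independently of $k$. Choose $\epsilon$ in Proposition \ref{prop:poly} small and then $k$ large. By \eqref{eq:gap} we can arrange that
\begin{enumerate}[label=(\Alph*)]
\item all $z$-exponents of the $f_\beta$, $\beta\in\cB$, lie in $\cA_0$;
\item $\cA_0+e_i\subset\cA$ for all $i$;
\item $(\lfloor kx_1\rfloor+1,\dots,\lfloor kx_n\rfloor+1)\in\cB$ for all $x\in\lambda^4\overline{\Omega^-}$.
\end{enumerate}
Consider the functions
\[
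\phi_\cA(z)=\frac1k\log\sum_{\alpha\in\cA}|z^\alpha|^2,\qquad
\phi_\cB(\zeta)=\frac1k\log\sum_{\beta\in\cB}|\zeta^\beta|^2,\qquad
\psi_s(\zeta)=\frac1k\log\sum_{\beta\in\cB}|f_{\beta,s}(\zeta)|^2.
\]
Each of the three families of polynomials contains the constant $1$ and a basis of the linear forms. For the third, this holds because $f_{e_1},\dots,f_{e_n}$ are linear with distinct initial terms. So all three functions are potentials on $\C^n$.

\begin{claim}\label{cl:convex}
The manifold $(\C^n,dd^c\phi_\cA)$ embeds symplectically in $X_\Omega$. The domain $X_{\lambda^4\Omega^-}$ embeds symplectically in $(\C^n,dd^c\phi_\cB)$ with image in a compact set $K$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:convex}]
The gradient $\nabla_t\phi_\cA$ is a convex combination of the points $\alpha/k$. As $\Omega$ is convex, it lies in the compact subset $\lambda\overline\Omega$ of $\Omega$. The first assertion follows from Lemma \ref{lem:toric}(1) and continuity.

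Let $x\in\lambda^4\overline{\Omega^-}$ have support $S\ne\emptyset$. The set $\cB$ is closed under decreasing coordinates. By (C), it contains the vertices of a box in $\R^S$ that has $kx$ in its interior. With $t_i=\log|\zeta_i|^2$ we have, on $\C^S$,
\[
\phi_\cB-\ip xt\ \ge\ \max_{\beta\in\cB\cap\R^S}\ip{\beta/k-x}{t}\longrightarrow\infty\qquad\text{as }t\to\infty\text{ in }\R^S.
\]
So the left hand side has a minimum. By Lemma \ref{lem:toric}(2), the image of the embedding $\Theta$ associated with $\phi_\cB$ contains the compact set $\mu^{-1}(\lambda^4\overline{\Omega^-})$. Take $K$ to be its preimage.
\end{proof}

It remains to glue the two potentials. Let $\chi$ be a compactly supported smooth function equal to $1$ near $K$. By \eqref{eq:limit}, $\psi_s\to\phi_\cB$ in $C^2$ on the support of $\chi$. We can therefore fix $s>0$ for which
\[
\psi=\chi\phi_\cB+(1-\chi)\psi_s
\]
is a potential on $\C^n$. Put $z=T_s\zeta$. By (A) and (B) there is a constant $C_s$ such that
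\[
\|z\|^2\sum_{\beta\in\cB}|f_{\beta,s}(\zeta)|^2\le C_s\|z\|^2\sum_{\alpha\in\cA_0}|z^\alpha|^2\le nC_s\sum_{\alpha\in\cA}|z^\alpha|^2.
\]
Hence $\phi_\cA\circ T_s-\psi\to\infty$ at infinity. For a large constant $C$, the potential
\[
\Phi=\rmax(\psi,\ \phi_\cA\circ T_s-C)
\]
equals $\phi_\cB$ near $K$ and equals $\phi_\cA\circ T_s-C$ outside a compact set. Claim \ref{cl:convex} and Lemma \ref{lem:moser} now give symplectic embeddings
\[
X_{\lambda^4\Omega^-}\hookrightarrow(\C^n,dd^c\Phi)\cong(\C^n,dd^c\phi_\cA)\hookrightarrow X_\Omega.\qedhere
\]
\end{proof}

\subsection{The concave case}\label{sec:concave}

\begin{proof}[Proof of Theorem \ref{thm:tor}(b)]
Fix $\lambda\in\,]0,1[$. It is enough to embed $X_{\lambda^4\Omega}$ in $X_{\lambda^{-2}\Omega^+}$. Let
\[
\Gamma=\R^n_{\ge0}\smallsetminus\Omega,\qquad
\Gamma^+=\R^n_{\ge0}\smallsetminus\Omega^+=\{y\mid Q(y)\subset\Gamma\}.
\]
Both sets are closed, are stable under increasing coordinates, and avoid $0$. Moreover, $\Gamma$ is convex. Choose an integer $M$ such that both contain every $x\in\R^n_{\ge0}$ with $|x|\ge M$, and put $c=\min_{y\in\Gamma^+}|y|>0$. For a positive integer $k$ let
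\[
\cB=\{\beta\in\N^n\cap k\lambda\Gamma^+\mid|\beta|\le kM\},\qquad
\cA=\{\alpha\in\N^n\cap k\lambda^2\Gamma\mid|\alpha|\le kM\}.
\]
Both sets contain all the vectors $kMe_i$, and neither contains $0$.

For $\beta\in\cB$ we have $Q(\beta)\subset k\lambda\Gamma$. Also $\#\cB\le(kM+1)^n$. Choose $\epsilon$ in Proposition \ref{prop:poly} small and then $k$ large. Using \eqref{eq:gap}, we can arrange that
\begin{enumerate}[label=(\Alph*$'$)]
\item all $z$-exponents of the $f_\beta$, $\beta\in\cB$, lie in $\cA$;
\item $(\lfloor ky_1\rfloor,\dots,\lfloor ky_n\rfloor)\in\cB$ for all $y\in\Gamma^+$ with $|y|\le M$;
\item $\bigl(\log(1+\#\cB)+n\bigr)/k<c(\lambda^{-1}-1)$.
\end{enumerate}
Let $U=\{\zeta\mid|\zeta_i|^2<e^{-1}\text{ for all }i\}$. For $\delta\in[0,1]$ define
\[
\phi_\delta(\zeta)=\frac1k\log\Bigl(\delta+\sum_{\beta\in\cB}|\zeta^\beta|^2\Bigr)+\frac{\|\zeta\|^2}{k},\qquad
g_\delta(z)=\frac\lambda k\log\Bigl(\delta+\sum_{\alpha\in\cA}|z^\alpha|^2\Bigr)+\|z\|^2.
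\]
These are potentials on $\C^n$ if $\delta>0$, and on $\C^n\smallsetminus\{0\}$ if $\delta=0$. The first will describe the target and the second the source.

\begin{claim}\label{cl:target}
For every $\delta\in\,]0,1]$, the manifold $(U,dd^c\phi_\delta)$ embeds symplectically in $X_{\lambda^{-2}\Omega^+}$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:target}]
Take a point of $U$ with all coordinates nonzero. Let $t_i=\log|\zeta_i|^2$, $v=-t$ and $x=\nabla_t\phi_\delta$. Since all $v_i>1$,
\[
m:=\min_{y\in\Gamma^+}\ip yv\ge c.
\]
The minimum is attained at some $y$ with $|y|\le M$. By (B$'$) there is $\beta\in\cB$ with $\ip\beta v\le km$.

The function $\ell(t)=\frac1k\log(\delta+\sum_{\beta\in\cB}e^{\ip\beta t})$ is convex, and we have just shown that $\ell(t)\ge-m$. Hence
\[
\ip{\nabla\ell(t)}{v}\le\ell(0)-\ell(t)\le\frac{\log(1+\#\cB)}{k}+m.
\]
The term $\|\zeta\|^2/k$ contributes $\frac1k\sum v_ie^{-v_i}\le n/k$ to $\ip xv$. By (C$'$) we obtain $\ip xv<m/\lambda$, so $\lambda x\notin\Gamma^+$. By continuity, the embedding of Lemma \ref{lem:toric} has its whole moment image in $\lambda^{-1}\overline{\Omega^+}\subset\lambda^{-2}\Omega^+$.
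\end{proof}

\begin{claim}\label{cl:source}
Let $R>0$ and $W=\{z\mid|z_i|^2<e^{-R}\text{ for all }i\}$. There is $\delta\in\,]0,1]$ such that $X_{\lambda^4\Omega}$ embeds symplectically in $(W,dd^cg_\delta)$.
\end{claim}

\begin{proof}[Proof of Claim \ref{cl:source}]
Choose $\tau>MR$ so large that
\[
-\lambda^3(1-\lambda)\tau+\log(1+\#\cA)+n<-MR,
\]
and put $\delta=e^{-k\lambda^2\tau}$. Let $x\in\lambda^4\Omega$ have support $S\neq\emptyset$, and consider
\[
h(t)=g_\delta|_{\C^S}-\ip xt\qquad\text{on }\{t\in\R^S\mid t_i\le-R\text{ for all }i\in S\}.
\]
The function $g_\delta$ is bounded below, and $x_i>0$ for $i\in S$. So $h\to\infty$ at infinity, and $h$ has a minimum. By Lemma \ref{lem:toric}(2), it suffices to show that the minimum is not attained on the boundary.

If $t_i=-R$ for some $i\in S$, the monomial $z_i^{kM}$ gives $h(t)\ge-MR$.

On the other hand, $\lambda^{-4}x$ can be separated from the closed convex set $\Gamma\cap\R^S$. This set is stable under increasing the coordinates in $S$, so the separating vector is nonnegative. After rescaling we get $v\in\R^S$ with
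\[
\ip xv<\lambda^4,\qquad\ip yv\ge1\quad\text{for all }y\in\Gamma\cap\R^S.
\]
Taking $y=Me_i$ gives $v_i\ge1/M$ for $i\in S$, so $-\tau v$ lies in the domain of $h$. Every $\alpha\in\cA\cap\R^S$ satisfies $\ip\alpha v\ge k\lambda^2$. Hence
\[
h(-\tau v)\le-\lambda^3\tau+\log(1+\#\cA)+n+\lambda^4\tau<-MR.
\]
The minimum is therefore interior.
\end{proof}

We now place the potential of Claim \ref{cl:source} inside that of Claim \ref{cl:target}. Let
\[
\psi_s(\zeta)=\frac1k\log\sum_{\beta\in\cB}|f_{\beta,s}(\zeta)|^2+\frac{\|\zeta\|^2}{k}.
\]
The monomials $\zeta^\beta$, $\beta\in\cB$, have no common zero on the unit sphere. By \eqref{eq:limit} the same is true of the $f_{\beta,s}$ for small $s$. These polynomials are homogeneous, so $\psi_s$ is then a potential on $\C^n\smallsetminus\{0\}$.

Let $\chi$ be a smooth function with compact support in $U$, equal to $1$ on an open ball $V$ around $0$. On the compact set $\operatorname{supp}\chi\smallsetminus V$, both $\psi_s$ and $\phi_\delta$ converge to $\phi_0$ in $C^2$ as $s,\delta\to0$. So we can fix small $s,\delta_0>0$ for which
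\[
\psi=\chi\psi_s+(1-\chi)\phi_{\delta_0}
\]
is a potential on $U\smallsetminus\{0\}$.

Put $z=T_s\zeta$ and $G(z)=\frac1k\log\sum_{\alpha\in\cA}|z^\alpha|^2$. By (A$'$), the difference $\psi-G$ is bounded above on $V\smallsetminus\{0\}$. We also have $g_\delta\ge\lambda G$, and $G\to-\infty$ at the origin. Therefore
\begin{equation}\label{eq:pole}
g_\delta\circ T_s-\psi\longrightarrow\infty\quad\text{as }\zeta\to0,\text{ uniformly in }\delta\in\,]0,1].
\end{equation}

The function $\psi$ is bounded below on $U\smallsetminus V$, and $g_\delta\circ T_s\le g_1\circ T_s$ is bounded above on $U$. Choose $C$ such that $g_\delta\circ T_s-C\le\psi-1$ on $U\smallsetminus V$ for all $\delta\in\,]0,1]$. By \eqref{eq:pole} there is a polydisk $W\subset T_s(V)$ as in Claim \ref{cl:source}, independent of $\delta$, such that $g_\delta\circ T_s-C\ge\psi+1$ on $T_s^{-1}(W)\smallsetminus\{0\}$.

Take the $\delta$ that Claim \ref{cl:source} provides for this $W$, and set
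\[
\Phi=\rmax(\psi,\ g_\delta\circ T_s-C).
\]
On $T_s^{-1}(W)\smallsetminus\{0\}$ this function equals $g_\delta\circ T_s-C$, so it extends to a potential on all of $U$. Outside the support of $\chi$ it equals $\phi_{\delta_0}$. Claims \ref{cl:source} and \ref{cl:target} and Lemma \ref{lem:moser} give symplectic embeddings
\[
X_{\lambda^4\Omega}\hookrightarrow(W,dd^cg_\delta)\hookrightarrow(U,dd^c\Phi)\cong(U,dd^c\phi_{\delta_0})\hookrightarrow X_{\lambda^{-2}\Omega^+}.\qedhere
\]
\end{proof}

\end{document}
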